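\documentclass{amsart}

\usepackage{amssymb,amsmath,mathrsfs}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\weyl}{\mathscr{W}}
\newcommand{\fact}{\mathscr{M}}
\newcommand{\alg}{\mathscr{A}}
\newcommand{\Ad}{\operatorname{Ad}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Rigidity of Weyl C*-Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

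\begin{abstract}
The Weyl algebra of a real symplectic space is the C*-algebra of the canonical commutation relations over that space. We classify these C*-algebras: two of them are *-isomorphic, or merely Morita equivalent, if and only if the symplectic spaces are isomorphic. No assumption is made on dimension or topology. In particular, the Weyl algebra determines the number of degrees of freedom, and we show that the $\mathrm{II}_1$ factor it generates does too. We also prove that a Schr\"odinger operator with a locally square integrable potential generates automorphisms of the Weyl algebra if and only if the potential is a polynomial of degree at most two. Our method is to regard a Weyl algebra as a union of noncommutative solenoids and to use their dual actions.
\end{abstract}
\maketitle

\section{Introduction}

The exponentiated form of the canonical commutation relations goes back to H. Weyl, and the C*-algebra which it defines has been a standard model for bosonic systems since the work of J. Manuceau \cite{Manuceau68} and J. Slawny \cite{Slawny72}; see \cite[Section 5.2]{BR97}. Slawny proved that a real symplectic space $(V,\sigma)$ determines this algebra uniquely, that the algebra is simple, and that it has a canonical representation of type $\mathrm{II}_1$. Symplectic isomorphisms induce *-isomorphisms, and quadratic Hamiltonians induce groups of automorphisms. The converse questions are much less well understood. Does the Weyl algebra determine the symplectic space? Which Schr\"odinger operators define a dynamics on it? To our knowledge, it has not even been decided whether the Weyl algebras for one and for two degrees of freedom are isomorphic.

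The usual invariants are of no help with the first question. D. Buchholz \cite{Buchholz14} recovered the number of degrees of freedom from the resolvent algebra by counting chains of primitive ideals, but a Weyl algebra has no nontrivial ideals. The $K$-groups and the trace classify the irrational rotation algebras \cite{Pimsner80,Rieffel81}, but they are the same for all nonzero symplectic spaces of cardinality continuum, as we explain in Remark (\ref{Ktheory}). Nor does this coincidence produce isomorphisms, since Weyl algebras are not separable: Farah and Katsura \cite{FK15}, and Farah and Manhal \cite{FM21}, built large families of nonisomorphic algebras with the same $K$-theory by coding combinatorial objects into commutation relations. As for the second question, Fannes and Verbeure \cite{FV74} showed in 1974 that, on the line, no nonconstant potential which is almost periodic, or bounded and integrable, gives a dynamics on the Weyl algebra. This lack of dynamics was a main motivation for the resolvent algebra \cite{BG08}. We know of no earlier result which covers general unbounded or singular potentials.

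We answer both questions. Theorem (\ref{classification}) shows that the symplectic space is a complete invariant of its Weyl algebra, both for *-isomorphism and for Morita equivalence. Theorem (\ref{schrodinger}) shows that, among all locally square integrable potentials in any dimension, only the polynomials of degree at most two preserve the Weyl algebra.

Our starting point is the work of Latr\'emoli\`ere and Packer \cite{LP} on noncommutative solenoids. They adjoin roots to the generators of a rotation algebra, so that the dual action of a torus becomes the ergodic action of a solenoid group. They then classify the resulting algebras by extracting a group isomorphism from a *-isomorphism, and by comparing the multipliers through the trace. A Weyl algebra is the union of algebras of this kind, and we follow the same plan. The difference is that the group isomorphism does not come from $K$-theory. It comes from the one-parameter subgroups of the solenoids, each of which is determined by its value at time one.

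Several other ideas are borrowed. Passing to invariant separable subalgebras is standard in nonseparable classification \cite{FK15}. Our lifting argument for flows is modeled on the theorems of Kallman \cite{Kallman71} and Moore \cite{Moore76} about groups of inner automorphisms in the separable setting. We use the determinant of de la Harpe and Skandalis \cite{HS84} in the manner of Exel's rotation numbers \cite{Exel87}. Almost periodicity as an obstruction to dynamics appears in \cite{FV74}, and high velocity limits are a familiar tool of scattering theory \cite{EW95}.

\bigskip The objects of our study are the following.

\begin{definition}\label{weyl-def}
A \emph{symplectic space} is a real vector space $V$ with a nondegenerate alternating bilinear form $\sigma$. Its \emph{Weyl algebra} $\weyl(V)=\weyl(V,\sigma)$ is the universal C*-algebra generated by unitaries $W(x)$, for $x\in V$, such that:
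\[
W(x)W(y)=e^{i\sigma(x,y)/2}\,W(x+y)\text{.}
\]
\end{definition}

We write $\widehat{D}$ for the compact dual of a discrete Abelian group $D$, and we always regard $V$ as discrete when forming $\widehat V$. The next facts are well known.

\begin{proposition}\label{fourier}
Let $(V,\sigma)$ be a symplectic space.
\begin{enumerate}
\item The group $\widehat V$ acts continuously on $\weyl(V)$ by $\chi\cdot W(x)=\chi(x)W(x)$. The automorphism $\theta_x=\Ad W(x)$ is the action of the character $\iota(x)=e^{i\sigma(x,\cdot)}$.
\item There is a unique tracial state $\tau$ on $\weyl(V)$. It is faithful, and $(W(x))_{x\in V}$ is an orthonormal basis of $L^2(\tau)$. Thus an element $a$ is determined by its Fourier coefficients $\tau(aW(x)^\ast)$, which vanish outside a countable set, the \emph{support} of $a$.
\item If $D$ is a subgroup of $V$, then deleting the Fourier coefficients outside $D$ defines a conditional expectation $E_D$ onto the C*-algebra $\weyl(D)$ generated by $\{W(x):x\in D\}$.
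\end{enumerate}
\end{proposition}

\begin{proof}
The action exists by universality, and the other claims in (1) are checked on generators. Averaging over $\widehat V$ gives a faithful tracial state which vanishes on $W(y)$ for $y\neq0$. Every tracial state vanishes on these unitaries, since it is invariant under all the $\theta_x$. Averaging over the annihilator of $D$ gives $E_D$.
\end{proof}

The second section describes the noncommutative solenoids inside $\weyl(V)$ and their normalizers. The third section determines the flows of inner automorphisms of a Weyl algebra, and then its Schr\"odinger flows. The last section contains the classification and its consequences for automorphisms. We leave open when one Weyl algebra embeds in another, and how much of the form $\sigma$ is retained by the $\mathrm{II}_1$ factor when $V$ has infinite dimension.

\section{Solenoidal subgroups of a symplectic space}

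Throughout this section, $(V,\sigma)$ is a symplectic space. We shall treat the Weyl algebra and its von Neumann algebra together.

\begin{notation}
Let $\fact(V)$ be the von Neumann algebra generated by $\weyl(V)$ on $L^2(\tau)$, and let $\fact(D)\subseteq\fact(V)$ be the one generated by $\weyl(D)$. The trace, the dual action, the Fourier coefficients and the expectations of Proposition (\ref{fourier}) all extend to $\fact(V)$.

The letter $\alg$ stands for either $\weyl$ or $\fact$. Topological terms refer to the C*-norm in the first case, and to the norm $\|a\|_2=\tau(a^\ast a)^{1/2}$ in the second. In both cases the unit ball is complete, and the product and the dual action are jointly continuous on bounded sets. We keep the same notations for the matrix algebras $M_k(\alg(V))$, where $\tau$ is the normalized trace and $W(x)$ means $1_k\otimes W(x)$.
\end{notation}

\begin{definition}
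A subgroup $D$ of $V$ is \emph{solenoidal} if it is a countable $\Q$-linear subspace on which $\sigma$ is nondegenerate.
\end{definition}

For such a group, $\widehat D$ is a product of countably many copies of the solenoid $\widehat\Q$. It acts on $\alg(D)$, because the action of $\chi\in\widehat V$ on this algebra depends only on $\chi|_D$.

\begin{example}
Let $V=\R^2$ and $\sigma(x,y)=2\pi\lambda(x_1y_2-x_2y_1)$ with $0<\lambda<1$. For $N>1$, the algebra $\weyl(\Z[1/N]^2)$ is the noncommutative solenoid of \cite{LP} with parameter $(\lambda/N^n)_{n\in\N}$. The group $\Q^2$ is solenoidal, and $\weyl(\Q^2)$ is the inductive limit of these algebras as $N$ runs through the factorials.
\end{example}

\begin{proposition}\label{solenoidal}
Every countable subset of $V$ lies in a solenoidal subgroup, and the union of an increasing sequence of solenoidal subgroups is solenoidal. If $D$ is solenoidal, then:
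\begin{enumerate}
\item The map $x\in D\mapsto\iota(x)|_D$ is injective.
\item The algebras $\alg(D)$ and $\alg(V)$ are simple unital C*-algebras.
\item If $(\kappa_t)_{t\in\R}$ is a continuous one-parameter subgroup of $\widehat D$ and $\kappa_1=\iota(x)|_D$ for some $x\in V$, then $\kappa_t=\iota(tx)|_D$ for all $t\in\R$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $D_0$ be the rational span of the given set. To obtain $D_{j+1}$ from $D_j$, adjoin for each nonzero $x\in D_j$ a vector $y$ with $\sigma(x,y)\neq0$, and take the rational span. Then $\bigcup_jD_j$ is solenoidal. The claim about increasing unions is clear.

Since $D$ is divisible, every additive map from $D$ to $2\pi\Z$ is zero. This gives (1), which says that the symmetrizer group of the multiplier is trivial. The same is true for $V$. The twisted group C*-algebra of a discrete Abelian group with trivial symmetrizer is simple and has a unique tracial state \cite{Slawny72}. So $\weyl(D)$ and $\weyl(V)$ are simple, while $\fact(D)$ and $\fact(V)$ are finite factors and hence simple as well.

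For (3), write $\kappa_t(y)=e^{itf(y)}$ with $f(y)\in\R$. The map $f-\sigma(x,\cdot)$ is additive on $D$ and takes values in $2\pi\Z$, so it is zero.
\end{proof}

To deal with Morita equivalence we need to work in corners. We now show that the unitaries which normalize a corner of a noncommutative solenoid act on it through the solenoid group.

\begin{notation}\label{groupG}
Let $D$ be solenoidal, let $B=M_k(\alg(D))$, and let $p\in B$ be a nonzero projection. We set:
\[
G=\{(b,\chi)\in B\times\widehat D: bb^\ast=p,\;\; b^\ast b=\chi\cdot p\}\text{.}
\]
This is a group for the product $(b,\chi)(b',\chi')=(b(\chi\cdot b'),\chi\chi')$, with unit $(p,1)$ and inverse $(b,\chi)^{-1}=(\chi^{-1}\cdot b^\ast,\chi^{-1})$. It is closed in the product of the unit ball of $B$ with $\widehat D$, so it is a Polish group. It acts on $pBp$ by the automorphisms $a\mapsto b(\chi\cdot a)b^\ast$.
\end{notation}

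\begin{lemma}\label{normalizer}
We use Notation (\ref{groupG}).
\begin{enumerate}
\item Let $u$ be a unitary of $pM_k(\alg(V))p$ such that $u(pBp)u^\ast=pBp$. Then some element of $G$ acts on $pBp$ as $\Ad u$.
\item If $(b,\chi)\in G$ acts trivially on $pBp$, then there exists $x\in D$ such that $\chi=\iota(x)|_D$ and $b\in\T\, pW(x)^\ast$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\beta=\Ad u$. As $u\neq0$, there exists $x\in V$ for which $b=E_D(uW(x)^\ast)$ is not zero. For $a\in pBp$ we have $\beta(a)uW(x)^\ast=uW(x)^\ast\theta_x(a)$, and applying $E_D$ gives:
\[
\beta(a)\,b=b\,\theta_x(a)\text{.}
\]
In particular $b=pb=b\theta_x(p)$. This relation and its adjoint show that $bb^\ast$ is central in $pBp$ and that $b^\ast b$ is central in $\theta_x(pBp)$. These corners are simple, so after rescaling we have $bb^\ast=p$ and $b^\ast b=\theta_x(p)$. Then $(b,\iota(x)|_D)$ is the element required in (1).

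Now let $(b,\chi)$ act trivially, so that $ab=b(\chi\cdot a)$ for $a\in pBp$. Since $B$ is simple and unital, there are finitely many $y_j\in Bp$ with $\sum_jy_jy_j^\ast=1$. Set $c=\sum_jy_j\,b\,(\chi\cdot y_j^\ast)$. For $a\in B$ we get:
\[
ac=\sum_{l,j}y_l(y_l^\ast ay_j)\,b\,(\chi\cdot y_j^\ast)=\sum_ly_l\,b\,\big(\chi\cdot(y_l^\ast a)\big)=c\,(\chi\cdot a)\text{,}
\]
and in the same way $pc=b$. Thus $c$ is nonzero and commutes with the scalar matrices, so $c\in\alg(D)$. Moreover $\theta_y(c)=\chi(y)c$ for all $y\in D$. Hence every $z$ in the support of $c$ satisfies $\chi=\iota(-z)|_D$. By Proposition (\ref{solenoidal}), there is only one such $z$, and (2) holds with $x=-z$.
\end{proof}

The last lemma of this section expresses the discontinuity of $t\mapsto W(tz)$.

\begin{lemma}\label{vanishing}
Let $z\in V\setminus\{0\}$ and let $(c_t)_{t\in\R}$ be a continuous path in $M_k(\alg(V))$. Then $\tau(c_tW(tz))\to0$ as $t\to0$ with $t\neq0$.
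\end{lemma}

\begin{proof}
We have $|\tau((c_t-c_0)W(tz))|\leq\|c_t-c_0\|_2$, so we may replace $c_t$ by $c_0$. The unitaries $W(tz)$ are orthonormal. By Bessel's inequality, for each $\varepsilon>0$ only finitely many $t$ satisfy $|\tau(c_0W(tz))|>\varepsilon$.
\end{proof}

\section{The flows of the Weyl $C^\ast$-algebras}

The one-parameter groups $t\mapsto W(tx)$ are discontinuous, yet they implement continuous flows. Our first theorem shows that they account for all flows of inner automorphisms, up to continuous perturbations. It therefore locates the vectors of $V$ within the abstract algebra.

\begin{theorem}\label{flows}
Let $(V,\sigma)$ be a symplectic space, let $p$ be a nonzero projection of $M_k(\alg(V))$, and let $C=pM_k(\alg(V))p$. Let $(u_t)_{t\in\R}$ be unitaries of $C$ such that $u_{s+t}=u_su_t$, and such that $t\mapsto u_tau_t^\ast$ is continuous for every $a\in C$. Then there is a unique $x\in V$ for which there exists a continuous path $(b_t)_{t\in\R}$ in $M_k(\alg(V))$, with $b_0=p$, satisfying:
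\begin{equation}\label{flow-form}
u_t\in\T\, b_tW(tx)\qquad\text{for all }t\in\R\text{.}
\end{equation}
\end{theorem}

\begin{proof}
We begin with a strong form of uniqueness. Suppose that $(x,b)$ and $(x',b')$ both satisfy Relation (\ref{flow-form}) for all \emph{rational} $t$, with $b$ and $b'$ continuous and bounded. For such $t$ we have:
\[
\left|\tau\big(b_t'^\ast b_tW(t(x-x'))\big)\right|=\tau(b_t'^\ast b'_t)=\tau(p)>0\text{.}
\]
So $x=x'$ by Lemma (\ref{vanishing}). Then $b_t\in\T b_t'$ for rational $t$, and for all real $t$ by continuity.

\bigskip Let $\beta_t=\Ad u_t$ and $B_D=M_k(\alg(D))$. We call a solenoidal subgroup $D$ \emph{adapted} if $B_D$ contains $p$ and $u_q$ for all $q\in\Q$, and if $pB_Dp$ is invariant under every $\beta_t$.

Every countable subset of $V$ lies in an adapted subgroup. Indeed, start with a solenoidal $D_0$ containing this subset and the supports of $p$ and of the $u_q$. Given $D_j$, choose a solenoidal $D_{j+1}\supseteq D_j$ containing the support of $\beta_q(a)$ for all $q\in\Q$ and all $a$ in a countable dense subset of $pB_{D_j}p$. By continuity, $\beta_t(pB_{D_j}p)\subseteq pB_{D_{j+1}}p$ for all real $t$. So $\bigcup_jD_j$ is adapted.

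\bigskip Fix an adapted $D$, and let $G$ be as in Notation (\ref{groupG}). The set:
\[
\Gamma=\{(t,b,\chi)\in\R\times G:\beta_t(a)=b(\chi\cdot a)b^\ast\text{ for all }a\in pB_Dp\}
\]
is a closed subgroup of $\R\times G$. It contains the central circle $Z=\{(0,\zeta p,1):\zeta\in\T\}$, and $\Gamma/Z$ is a Polish group. By Lemma (\ref{normalizer}), the first coordinate defines a continuous surjective morphism $\Gamma/Z\to\R$ with countable kernel. The kernel is discrete by the Baire category theorem. The morphism is open, as is any continuous surjective morphism of Polish groups \cite[Theorem 2.3.3]{Gao09}. It is therefore a local isomorphism, and its local inverse extends to a continuous morphism $\R\to\Gamma/Z$ which is a section.

The map $\Gamma\to\Gamma/Z$ is a locally trivial circle bundle: a section near the unit is obtained by requiring $\tau(b)>0$. So our morphism lifts to a continuous path $t\mapsto(t,b_t,\kappa_t)$ in $\Gamma$ with $b_0=p$, and $\kappa$ is a continuous one-parameter subgroup of $\widehat D$.

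Since $u_1\in B_D$, the triple $(1,u_1,1)$ also lies in $\Gamma$. Comparing it with $(1,b_1,\kappa_1)$, we deduce from Lemma (\ref{normalizer}) that $\kappa_1=\iota(x)|_D$ for some $x\in D$. By Proposition (\ref{solenoidal}), we then have $\kappa_t=\iota(tx)|_D$ for all $t$. Hence $b_tW(tx)$ is a unitary of $C$, and:
\begin{equation}\label{local-form}
\beta_t=\Ad(b_tW(tx))\quad\text{on }pB_Dp\text{, for all }t\in\R\text{.}
\end{equation}
When $t$ is rational, both $u_t$ and $b_tW(tx)$ lie in $pB_Dp$, which has trivial center. So Relation (\ref{flow-form}) holds for rational $t$.

By the first paragraph, neither $x$ nor the sets $\T b_t$ depend on $D$. Every element of $C$ lies in $pB_Dp$ for some adapted $D$, so Identity (\ref{local-form}) holds on all of $C$. As $C$ has trivial center, Relation (\ref{flow-form}) holds for all real $t$.
\end{proof}

\bigskip We now turn to the flows generated by Schr\"odinger operators. The rest of this section is not needed for the isomorphism problem.

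\begin{notation}\label{schrodinger-notation}
Let $Q$ and $P=-i\nabla$ be the position and momentum operators on $L^2(\R^n)$. For $x=(\xi,a)\in\R^n\times\R^n$, the unitaries $W(x)=e^{i(\xi\cdot Q+a\cdot P)}$ define the Schr\"odinger representation of $\weyl(\R^{2n})$, which is faithful and irreducible. We denote its range by $\weyl_n$. We write $S_a=e^{ia\cdot P}$, so that $S_a\psi=\psi(\cdot+a)$, and we write $\mu_\xi=\Ad e^{i\xi\cdot Q}$.

Let $U\in L^2_{\mathrm{loc}}(\R^n)$ be real valued. Let $H$ be any self-adjoint extension of the operator $-\frac12\Delta+U$ defined on $C_c^\infty(\R^n)$, and let $\gamma_t=\Ad e^{itH}$.
\end{notation}

A fast particle observed for a short time does not feel the potential. On the other hand, an element of $\weyl_n$ looks the same at arbitrarily large momenta as it does at rest, because the dual group is compact. The next lemma records both facts.

\begin{lemma}\label{boost}
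Let $a\in\R^n$, let $\mathcal F\subseteq\weyl_n$ be finite, and let $\varepsilon>0$. Let $(t_m)_{m\in\N}$ be nonzero real numbers which tend to $0$. Then there exist $\xi_m\in\R^n$ such that:
\begin{enumerate}
\item $\|\mu_{\xi_m}(y)-y\|<\varepsilon$ for all $y\in\mathcal F$ and $m\in\N$,
\item $\mu_{\xi_m}^{-1}\gamma_{t_m}\mu_{\xi_m}(y)$ converges strongly to $S_ayS_a^\ast$ for every bounded operator $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $\xi$ which satisfy the inequalities in (1) form the preimage of a neighborhood of the unit under the morphism $\xi\mapsto\iota(\xi,0)$ from $\R^n$ to a compact group. Finitely many translates of this set therefore cover $\R^n$. So we can choose $\xi_m$ in it with $\xi_m-a/t_m$ bounded, and then $t_m\xi_m\to a$.

The self-adjoint operator:
\[
H_m=t_m\left(e^{-i\xi_m\cdot Q}He^{i\xi_m\cdot Q}-\tfrac12|\xi_m|^2\right)
\]
agrees with $t_mH+t_m\xi_m\cdot P$ on $C_c^\infty(\R^n)$. Let $\psi\in C_c^\infty(\R^n)$. Differentiating the function $r\mapsto e^{i(1-r)H_m}S_{ra}\psi$, we obtain:
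\[
\|e^{iH_m}\psi-S_a\psi\|\leq\sup_{0\leq r\leq1}\left\|\big(t_mH+(t_m\xi_m-a)\cdot P\big)S_{ra}\psi\right\|\text{.}
\]
The functions $S_{ra}\psi$ are supported in a fixed compact set, on which $U$ is square integrable, so the right hand side tends to zero. Thus the unitaries $e^{iH_m}$ converge strongly to $S_a$, and their adjoints converge strongly to $S_a^\ast$. Since $\mu_{\xi_m}^{-1}\gamma_{t_m}\mu_{\xi_m}=\Ad e^{iH_m}$, this proves (2).
\end{proof}

We shall use twice that an uncountable subset of a separable metric space contains one of its own accumulation points.

\begin{lemma}\label{continuity}
Assume that $\gamma_t(\weyl_n)=\weyl_n$ for all $t\in\R$. Let $y\in\weyl_n$ and $a\in\R^n$.
\begin{enumerate}
\item The map $s\mapsto\gamma_s(S_a)\,y\,\gamma_s(S_a)^\ast$ is norm continuous.
\item If the orbit $\{\gamma_r(y):r\in\R\}$ is norm separable, then $y$ commutes with $S_a$.
\end{enumerate}
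\end{lemma}

\begin{proof}
The map in (1) is strongly continuous, so it suffices to show that its range is totally bounded in norm. Let $\varepsilon>0$. Each $\gamma_r(y)$ lies within $\varepsilon$ of a finite combination of Weyl unitaries with coefficients in $\Q+i\Q$. Hence there are $J\geq1$ and $\lambda_1,\ldots,\lambda_J\in\C$ such that, for uncountably many $r\in\R$, we can choose $x_1(r),\ldots,x_J(r)\in\R^{2n}$ with:
\[
\Big\|\gamma_r(y)-\sum_{j=1}^J\lambda_jW(x_j(r))\Big\|<\varepsilon\text{.}
\]
The points $(r,x_1(r),\ldots,x_J(r))$ form an uncountable subset of a Euclidean space. So, among these times, there are $r$ and $r_m\neq r$ such that $r_m\to r$ and $x_j(r_m)\to x_j(r)$ for all $j$. We set:
\[
t_m=r_m-r,\qquad y_j=\lambda_j\gamma_{-r}\big(W(x_j(r))\big),\qquad z_{j,m}=\gamma_{-r}\big(W(x_j(r))^\ast W(x_j(r_m))\big)\text{.}
\]
Then:
\begin{equation}\label{two-scales}
\Big\|\gamma_{t_m}(y)-\sum_jy_jz_{j,m}\Big\|<\varepsilon\text{.}
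\end{equation}
If $\delta_m\to0$ in $\R^{2n}$, then $(W(\delta_m))_m$ is a central sequence of $\weyl_n$ for the norm. Automorphisms preserve central sequences, so each $(z_{j,m})_m$ is a central sequence of unitaries.

Now fix $s\in\R$, and let $y'$, $y_j'$ and $z'_{j,m}$ be the images of $y$, $y_j$ and $z_{j,m}$ under $\gamma_{-s}$. We apply Lemma (\ref{boost}) to the set $\{y',y_1',\ldots,y_J'\}$, the number $\varepsilon/J$ and the sequence $(t_m)_m$. Since $\gamma_{-s}$ commutes with $\gamma_{t_m}$, Inequality (\ref{two-scales}) gives:
\begin{equation}\label{boosted}
\Big\|\mu_{\xi_m}^{-1}\gamma_{t_m}\mu_{\xi_m}(y')-\sum_jy_j'\,\mu_{\xi_m}^{-1}(z'_{j,m})\Big\|<3\varepsilon\text{.}
\end{equation}
The automorphisms $\mu_{\xi_m}$ commute with every $\theta_x$, so that:
\[
\big\|\theta_x\big(\mu_{\xi_m}^{-1}(z'_{j,m})\big)-\mu_{\xi_m}^{-1}(z'_{j,m})\big\|=\|\theta_x(z'_{j,m})-z'_{j,m}\|\longrightarrow0\text{.}
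\]
Along a subsequence, each $\mu_{\xi_m}^{-1}(z'_{j,m})$ thus converges weakly to an operator which commutes with $\weyl_n$. By irreducibility, this limit is a scalar $\zeta_j$ with $|\zeta_j|\leq1$. We take weak limits in Inequality (\ref{boosted}) and then apply $\gamma_s$, to get:
\[
\Big\|\gamma_s(S_a)\,y\,\gamma_s(S_a)^\ast-\sum_j\zeta_jy_j\Big\|\leq3\varepsilon\text{.}
\]
The elements $y_j$ do not depend on $s$. So the range of our map lies within $3\varepsilon$ of a compact set, which proves (1).

\bigskip Under the hypothesis of (2), the pairs $(r,\gamma_r(y))$ form an uncountable separable set. Hence there are $r_m\neq r$ with $r_m\to r$ and $\|\gamma_{r_m}(y)-\gamma_r(y)\|\to0$. Thus $\|\gamma_{t_m}(y)-y\|\to0$ for $t_m=r_m-r$. Given $\varepsilon>0$, we apply Lemma (\ref{boost}) to $\{y\}$ and obtain:
\[
\|S_ayS_a^\ast-y\|\leq\liminf_m\|\mu_{\xi_m}^{-1}\gamma_{t_m}\mu_{\xi_m}(y)-y\|\leq2\varepsilon\text{.}
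\]
As $\varepsilon$ is arbitrary, (2) follows.
\end{proof}

\begin{theorem}\label{schrodinger}
Let $U\in L^2_{\mathrm{loc}}(\R^n)$ be real valued, and let $H$ be a self-adjoint extension of $-\frac12\Delta+U$ defined on $C_c^\infty(\R^n)$. The following assertions are equivalent:
\begin{enumerate}
\item We have $e^{itH}\weyl_ne^{-itH}\subseteq\weyl_n$ for all $t\in\R$,
\item The potential $U$ agrees almost everywhere with a polynomial of degree at most two.
\end{enumerate}
\end{theorem}

\begin{proof}
It is classical that (2) implies (1). In this case the operator is essentially self-adjoint \cite[Theorem X.38]{RS75}, and $e^{itH}$ is a scalar multiple of the product of a Weyl unitary and a metaplectic operator. So $\gamma_t$ maps Weyl unitaries to multiples of Weyl unitaries \cite[Chapter 4]{Folland89}.

Assume (1). As it holds for both $t$ and $-t$, we have $\gamma_t(\weyl_n)=\weyl_n$. Fix $a,b\in\R^n$ and define:
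\[
g(s,r)=\gamma_s(S_a)\,\gamma_r(S_b)\,\gamma_s(S_a)^\ast\,\gamma_r(S_b)^\ast\in\weyl_n\text{.}
\]
By the first part of Lemma (\ref{continuity}), the map $g$ is norm continuous in each variable separately. Its range thus lies in the norm closure of $g(\Q^2)$, and is separable. Since $\gamma_r(g(s,0))=g(s+r,r)$, the second part of Lemma (\ref{continuity}) shows that $g(s,0)$ commutes with all translations.

Let $H_c=S_cHS_c^\ast$ for $c\in\R^n$. This operator acts on $C_c^\infty(\R^n)$ as $-\frac12\Delta+U(\cdot+c)$, and:
\[
g(s,0)=e^{isH}\,e^{-isH_a}\,e^{isH_{a+b}}\,e^{-isH_b}\text{.}
\]
Denote the four factors by $R_1,\ldots,R_4$, so that $g(s,0)-1=\sum_jR_1\cdots R_{j-1}(R_j-1)$. For $\psi\in C_c^\infty(\R^n)$ we deduce that:
\[
\lim_{s\to0}\frac{g(s,0)\psi-\psi}{is}=\big(U-U(\cdot+a)+U(\cdot+a+b)-U(\cdot+b)\big)\psi\text{.}
\]
Hence multiplication by this second difference of $U$ commutes with all translations on $C_c^\infty(\R^n)$. So every third difference of $U$ vanishes as a distribution. All third derivatives of $U$ then vanish, which is (2).
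\end{proof}

\begin{example}
Theorem (\ref{schrodinger}) shows that the Weyl algebra is not preserved by any anharmonic oscillator, nor by the Coulomb Hamiltonian of any atom. Both are outside the scope of \cite{FV74}.
\end{example}

\section{The isomorphism problem}

We first explain why the invariant used for rotation algebras and noncommutative solenoids cannot be used here. This remark plays no role in the proofs.

\begin{remark}\label{Ktheory}
By \cite{Elliott84}, the groups $K_0(\weyl(V))$ and $K_1(\weyl(V))$ are the even and odd parts of the exterior algebra of $V$ over $\Z$, and the trace maps $x\wedge y$ to $\sigma(x,y)/2\pi$, up to a sign convention. Suppose that $V$ has cardinality $2^{\aleph_0}$. Then $K_1$ is a rational vector space of dimension $2^{\aleph_0}$. Moreover $K_0=\Z[1]\oplus E$, where $E$ is a rational vector space which the trace maps onto $\R$. The kernel of this map contains $x\wedge\lambda x$ for all $\lambda\in\R$, so it has dimension $2^{\aleph_0}$. Thus the $K$-groups, the class of the unit and the pairing with the trace do not depend on $(V,\sigma)$.
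\end{remark}

Theorem (\ref{flows}) provides the substitute. In what follows, $(V,\sigma)$ and $(V',\sigma')$ are symplectic spaces.

\begin{proposition}\label{linear-part}
Let $p\in M_k(\alg(V))$ be a nonzero projection, and let $\varphi$ be a *-isomorphism from $\alg(V')$ onto $pM_k(\alg(V))p$. For each $v\in V'$, there is a unique vector $T_\varphi v\in V$ such that:
\[
\varphi(W(tv))\in\T\, b_tW(tT_\varphi v)\qquad\text{for all }t\in\R\text{,}
\]
for some continuous path $b$ with $b_0=p$. The map $T_\varphi:V'\to V$ is real linear and injective.
\end{proposition}

\begin{proof}
By uniqueness of the trace, $\varphi$ preserves the normalized traces, so it is a homeomorphism. Hence Theorem (\ref{flows}) applies to $u_t=\varphi(W(tv))$ and defines $T=T_\varphi$. Rescaling $t$ shows that $T(\lambda v)=\lambda Tv$ for $\lambda\in\R$. If $b$ and $c$ are the paths for $v$ and $w$, then:
\[
\varphi(W(t(v+w)))\in\T\, b_tW(tTv)\,c_tW(tTw)=\T\, b_t\,\theta_{tTv}(c_t)\,W(t(Tv+Tw))\text{.}
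\]
The path $t\mapsto b_t\theta_{tTv}(c_t)$ is continuous, so $T(v+w)=Tv+Tw$ by uniqueness.

If $Tv=0$, then $|\tau(\varphi(W(tv)))|=|\tau(b_t)|$ is nonzero for small $t$. So $\tau(W(tv))\neq0$ for some $t\neq0$, which forces $v=0$.
\end{proof}

\begin{corollary}\label{factors}
If $\fact(V')$ is isomorphic to an amplification of $\fact(V)$, then $V$ and $V'$ have the same dimension over $\R$. In particular, the $\mathrm{II}_1$ factors $\fact(\R^{2n})$, for $n\geq1$, are pairwise not stably isomorphic.
\end{corollary}

\begin{proof}
The hypothesis is symmetric in $V$ and $V'$, so Proposition (\ref{linear-part}) gives linear injections in both directions.
\end{proof}

To recover the form $\sigma$, we return to C*-algebras. We need one-parameter groups in a corner to stand in for the Weyl unitaries. They come from the usual Grassmann connection of a smooth projection. For a subspace $F$ of $V$, we denote by $F^\perp$ its orthogonal for $\sigma$.

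\begin{lemma}\label{connection}
Every projection of $M_k(\weyl(V))$ is unitarily equivalent to a projection $p$ with the following properties.
\begin{enumerate}
\item There is a finite dimensional subspace $F$ such that $V=F\oplus F^\perp$ and $p\in M_k(\weyl(F))$.
\item For each $x\in V$, there is a continuous path of unitaries $d^x_t\in M_k(\weyl(F))$ such that $t\mapsto d^x_tW(tx)$ is a one-parameter group which commutes with $p$. If $x\in F^\perp$, then $d_t^x=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Approximate the given projection by a self-adjoint element with finite support, and let $p$ be the nearby projection obtained from it by holomorphic functional calculus. The finite support lies in a finite dimensional subspace $F$ on which $\sigma$ is nondegenerate. This gives (1).

For $x\in V$, the map $t\mapsto\theta_{tx}(p)$ is differentiable by construction. Let $\dot p$ be its derivative at $0$, and let $h=\dot pp-p\dot p$. Then $h^\ast=-h$, and $hp-ph=\dot p$ because $\dot p=\dot pp+p\dot p$. Let $d_t$ be the solution in $M_k(\weyl(F))$ of:
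\[
d_t'=-d_t\,\theta_{tx}(h),\qquad d_0=1\text{.}
\]
It is unitary, and $d_{s+t}=d_s\theta_{sx}(d_t)$ by uniqueness of solutions. So $d_tW(tx)$ is a one-parameter group. The derivative of $d_t\theta_{tx}(p)d_t^\ast$ is $d_t\theta_{tx}(\dot p-hp+ph)d_t^\ast=0$, so this group commutes with $p$. If $x\in F^\perp$, then $h=0$.
\end{proof}

We recall the determinant of \cite[Lemme 1]{HS84}. In a unital C*-algebra with a tracial state, every norm continuous path of unitaries $(w_s)_{s\in[0,1]}$ has a real determinant $\operatorname{Det}(w)$. It is unchanged by homotopies with fixed endpoints and by conjugation with a fixed unitary. It is additive for concatenations and for pointwise products. We normalize it so that the scalar path $s\mapsto e^{is\lambda}$ has determinant $\lambda$.

\bigskip We can now classify the Weyl algebras.

\begin{theorem}\label{classification}
Let $(V,\sigma)$ and $(V',\sigma')$ be real symplectic spaces. The following assertions are equivalent:
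\begin{enumerate}
\item There is a real linear bijection $T:V'\to V$ such that $\sigma(Tv,Tw)=\sigma'(v,w)$ for all $v,w\in V'$,
\item The C*-algebras $\weyl(V')$ and $\weyl(V)$ are *-isomorphic,
\item The C*-algebras $\weyl(V')$ and $\weyl(V)$ are Morita equivalent.
\end{enumerate}
Moreover, for every *-isomorphism $\varphi:\weyl(V')\to\weyl(V)$, the map $T_\varphi$ satisfies \textup{(1)}.
\end{theorem}

\begin{proof}
It is clear that (1) implies (2) and that (2) implies (3). Assume (3). As both algebras are unital, there is a *-isomorphism $\varphi$ from $\weyl(V')$ onto a corner $C=pM_k(\weyl(V))p$ \cite[Proposition 2.1]{Rieffel81}. We may assume that $p$, $F$ and $d^x$ are as in Lemma (\ref{connection}). When $\varphi$ is a *-isomorphism onto $\weyl(V)$, we take $k=1$, $p=1$ and $F=\{0\}$. Let $T=T_\varphi$, and for $x\in V$ set:
\[
R^x_t=p\,d^x_tW(tx)\text{.}
\]
This is a one-parameter group of unitaries of $C$ which implements a continuous flow.

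\bigskip We first prove that $T$ is surjective. Let $x\in V$. By Theorem (\ref{flows}) applied in $\weyl(V')$, there are $v\in V'$ and a continuous path $b'$ such that $\varphi^{-1}(R^x_t)\in\T b_t'W(tv)$. If $b$ is the path for $v$ in Proposition (\ref{linear-part}), then:
\[
p\,d^x_tW(tx)=R_t^x\in\T\,\varphi(b'_t)\,b_t\,W(tTv)\text{.}
\]
The uniqueness in Theorem (\ref{flows}) gives $x=Tv$. So $T$ is a linear bijection.

\bigskip Next, we prove that:
\begin{equation}\label{forms}
\sigma'(v,w)=\sigma(Tv,Tw)\qquad\text{for all }v,w\in V'\text{ with }Tv\in F^\perp\text{.}
\end{equation}
Let $x=Tv$ and $y=Tw$, and write $X_s=R^x_s=pW(sx)$ and $Y_t=R^y_t$. Since $W(sx)$ commutes with $M_k(\weyl(F))$, we have $X_sY_tX_s^\ast=e^{ist\sigma(x,y)}Y_t$. Multiplying the paths of Proposition (\ref{linear-part}) on the right by $(d^x_s)^\ast$ and $(d^y_t)^\ast$, we obtain continuous paths $b$ and $c$ of unitaries of $C$, starting at $p$, such that:
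\[
\varphi(W(sv))\in\T\, b_sX_s\quad\text{and}\quad\varphi(W(tw))\in\T\, c_tY_t\text{.}
\]
Let $f(s,t)=X_sc_tX_s^\ast c_t^\ast$. We apply $\varphi$ to the commutator of $W(sv)$ and $W(w)$. The scalars cancel, and we find:
\[
e^{is\sigma'(v,w)}p=(b_sX_s)(c_1Y_1)(b_sX_s)^\ast(c_1Y_1)^\ast
=e^{is\sigma(x,y)}\;b_s\;f(s,1)\;(c_1Y_1)b_s^\ast(c_1Y_1)^\ast\text{.}
\]
We take determinants in $C$ of these paths, for $s\in[0,1]$. The contributions of $b_s$ and of the conjugate of $b_s^\ast$ are opposite, so:
\[
\sigma'(v,w)-\sigma(x,y)=\operatorname{Det}(f(\cdot,1))\text{.}
\]
The map $f$ is jointly continuous on $[0,1]^2$, and it equals $p$ when $s=0$ or $t=0$. By homotopy invariance:
\[
\operatorname{Det}(f(\cdot,1))=\operatorname{Det}(f(1,\cdot))=\operatorname{Det}(X_1cX_1^\ast)-\operatorname{Det}(c)=0\text{.}
\]
This proves Identity (\ref{forms}). When $F=\{0\}$, it says that $T_\varphi$ preserves the forms, which is the last assertion of the theorem.

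\bigskip In general, let $\sigma''$ be the nondegenerate form on $V$ obtained by transporting $\sigma'$ along $T$. By Identity (\ref{forms}), the decomposition $V=F\oplus F^\perp$ is orthogonal for $\sigma''$ as well as for $\sigma$, and the two forms agree on $F^\perp$. Both are therefore nondegenerate on $F$. Since $F$ has finite dimension, a linear automorphism of $F$ carries one of them to the other. We extend it by the identity on $F^\perp$ and compose it with $T$ to obtain (1).
\end{proof}

For the usual spaces of test functions, the Weyl algebra also retains the topology.

\begin{corollary}
Let $V$ and $V'$ be Fr\'echet spaces with separately continuous symplectic forms. If $\weyl(V)$ and $\weyl(V')$ are Morita equivalent, then $V$ and $V'$ are linearly homeomorphic. In particular, for the form $\operatorname{Im}\langle\cdot,\cdot\rangle$, the Weyl algebras over the following spaces are pairwise not Morita equivalent: $\C^n$ for $n\geq1$, the complex spaces $\ell^r$ for $1\leq r\leq2$, and the complex Schwartz space $\mathcal S(\R)$.
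\end{corollary}

\begin{proof}
Let $T$ be given by Theorem (\ref{classification}). If $v_j\to0$ and $Tv_j\to y$, then $\sigma(y,Tw)=\lim_j\sigma'(v_j,w)=0$ for all $w\in V'$, so $y=0$. By the closed graph theorem, $T$ is a homeomorphism. The listed spaces are pairwise nonisomorphic as real Fr\'echet spaces.
\end{proof}

Definition (\ref{weyl-def}) also makes sense for degenerate forms \cite{MSTV73}, and the classification extends to this case.

\begin{corollary}
Let $\sigma$ and $\sigma'$ be alternating bilinear forms on real vector spaces $V$ and $V'$, with kernels $N$ and $N'$. The following assertions are equivalent:
\begin{enumerate}
\item The symplectic spaces $V/N$ and $V'/N'$ are isomorphic, and $N$ and $N'$ have the same cardinality,
\item The C*-algebras $\weyl(V,\sigma)$ and $\weyl(V',\sigma')$ are *-isomorphic,
\item The C*-algebras $\weyl(V,\sigma)$ and $\weyl(V',\sigma')$ are Morita equivalent.
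\end{enumerate}
\end{corollary}

\begin{proof}
A linear complement of $N$ gives $\weyl(V,\sigma)\cong C(\widehat N)\otimes\weyl(V/N)$. The cardinality of a nonzero real vector space equals its dimension over $\Q$. So real vector spaces of equal cardinality are isomorphic as groups, and (1) implies (2), which implies (3).

The center of $\weyl(V,\sigma)$ is $C(\widehat N)$. It is $\C$ if $N=\{0\}$, and otherwise its density character is the cardinality of $N$. Every simple quotient of $\weyl(V,\sigma)$ is isomorphic to $\weyl(V/N)$. Morita equivalent unital C*-algebras have isomorphic centers, and their simple quotients correspond up to Morita equivalence. So (3) implies (1) by Theorem (\ref{classification}).
\end{proof}

We now describe what Theorem (\ref{classification}) says about automorphisms. Each element $T$ of the symplectic group $\mathrm{Sp}(V)$ defines a \emph{Bogoliubov automorphism} $\rho_T:W(x)\mapsto W(Tx)$. A representation $\pi$ is \emph{regular} if $t\mapsto\pi(W(tx))$ is strongly continuous for each $x\in V$.

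\begin{corollary}\label{automorphisms}
Let $(V,\sigma)$ be a symplectic space.
\begin{enumerate}
\item The map $\varphi\mapsto T_\varphi$ is a group morphism from $\mathrm{Aut}(\weyl(V))$ onto $\mathrm{Sp}(V)$. It is split by $\rho$, and it is trivial on the inner automorphisms and on the dual action.
\item For each $\varphi\in\mathrm{Aut}(\weyl(V))$, there exists $\chi\in\widehat V$ such that $\pi\circ\varphi\circ\chi^{-1}$ is regular whenever $\pi$ is regular.
\item Every automorphism of $\weyl_n$ is the composition of an automorphism from the dual action with the conjugation by a unitary of $L^2(\R^n)$.
\end{enumerate}
\end{corollary}

\begin{proof}
If $\psi(W(tv))\in\T b_tW(tT_\psi v)$, then $\varphi\psi(W(tv))\in\T\varphi(b_t)\varphi(W(tT_\psi v))$. So $T_{\varphi\psi}=T_\varphi T_\psi$ for any two composable *-isomorphisms of Weyl algebras. Clearly $T_{\rho_T}=T$, and the dual action only changes the scalars. Last, $uW(tv)u^\ast=u\theta_{tv}(u^\ast)W(tv)$ for any unitary $u$. This proves (1).

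Let $T=T_\varphi$, let $(e_j)_j$ be a basis of $V$ over $\R$, and write:
\[
\varphi(W(te_j))=\zeta_j(t)\,b_{j,t}\,W(tTe_j)
\]
with $b_{j,t}$ continuous in $t$ and $\zeta_j(t)\in\T$. Then $b_{j,s}\theta_{sTe_j}(b_{j,t})b_{j,s+t}^\ast$ is a continuous scalar multiplier of $\R$. Any such multiplier is the coboundary of a continuous function \cite{Bargmann54}. After adjusting $b_{j,t}$ by this function, $\zeta_j$ becomes a character of the discrete group $\R$. Let $\chi(\sum_jt_je_j)=\prod_j\zeta_j(t_j)$. If $\pi$ is regular, then $\pi\circ\varphi\circ\chi^{-1}$ is strongly continuous along each line $\R e_j$, and hence along every line by the Weyl relations. This proves (2).

Assertion (3) follows from (2) and the Stone--von Neumann theorem, by which every irreducible regular representation of $\weyl_n$ is equivalent to the Schr\"odinger representation.
\end{proof}

\bigskip We close with an application to linear dynamics. No isomorphism of Weyl algebras can identify two linear systems which are not already linearly equivalent, even up to inner automorphisms.

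\begin{corollary}
Let $L:K\to\mathrm{Sp}(V)$ and $L':K\to\mathrm{Sp}(V')$ be representations of a group $K$. The following assertions are equivalent:
\begin{enumerate}
\item There is a symplectic isomorphism $T:V'\to V$ such that $TL'_g=L_gT$ for all $g\in K$,
\item There are a *-isomorphism $\varphi:\weyl(V')\to\weyl(V)$ and unitaries $u_g\in\weyl(V)$ such that $\varphi\circ\rho_{L'_g}=\Ad u_g\circ\rho_{L_g}\circ\varphi$ for all $g\in K$.
\end{enumerate}
\end{corollary}

\begin{proof}
Given (1), take $\varphi(W(v))=W(Tv)$ and $u_g=1$. Given (2), take $T=T_\varphi$, and use Theorem (\ref{classification}) with the composition rule from the proof of Corollary (\ref{automorphisms}).
\end{proof}

\end{document}
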